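\documentclass[10pt]{article}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\eps{\varepsilon}
\def\dx{\,{\rm d}x}
\def\dt{\,{\rm d}t}
\def\ds{\,{\rm d}s}
\DeclareMathOperator{\ind}{ind}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\title{Morse index bounds for Gelfand type problems in arbitrary open sets up to dimension nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A priori bounds in terms of the Morse index are proved for the Dirichlet problem $-\Delta u=\lambda f(u)$ in an arbitrary bounded open set of $\R^n$, in the optimal range $3\le n\le 9$. For a positive, nondecreasing and convex $f$, the index controls the supremum in every domain if and only if $tf'(t)/f(t)\to+\infty$. The bound is then explicit and depends neither on the domain nor on $\lambda$. For $f(u)=e^u$ it is linear in the index, which is the best possible order. We deduce that every such problem has infinitely many degenerate solutions, and that solutions of bounded index are compact under Mosco convergence of the domains.
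\end{abstract}

\section{Introduction}

We look for a priori bounds, in terms of the Morse index, for the solutions of
\begin{equation}\label{EqG}
\left\lbrace
\begin{array}{l}
-\Delta u=\lambda f(u)\hbox{ in }\Omega,\\
u=0\hbox{ on }\partial\Omega,
\end{array}\right.
\end{equation}
when nothing is assumed about the bounded open set $\Omega\subset\R^n$. Its boundary may have cusps, infinitely many components or fractal parts.

Problem~\eqref{EqG} comes from the theory of thermal ignition~\cite{Gelfand}. The unknown $u$ is the steady temperature of a reacting medium in a vessel with a cooled wall, $\lambda$ measures the intensity of the reaction, and the model nonlinearity is $f(u)=e^u$. The Morse index $\ind(u)$ is the number of unstable modes of this state. For $n\ge 3$ the problem is supercritical. Already in a ball there are arbitrarily large solutions, and for $n\ge10$ they are even stable~\cite{JL}. One thus asks whether, in lower dimensions, a large solution must be very unstable.

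Stable solutions, $i.e.$ those of index zero, are well understood in regular domains. For the exponential and for powers they were estimated by Crandall and Rabinowitz~\cite{CR}. Cabr\'e, Figalli, Ros-Oton and Serra~\cite{CFRS} treated all nonnegative, nondecreasing and convex nonlinearities in $C^3$ domains for $n\le9$, and Erneta~\cite{Erneta} lowered the regularity to $C^{1,1}$. See Ref.~\cite{Cabre} for a recent survey.

The use of a nonzero index to bound solutions goes back to Bahri and Lions~\cite{BL} in the subcritical case, where explicit estimates are also known~\cite{Yang,MHY}. For supercritical powers we refer to Farina~\cite{Farina}. In smooth domains, Dancer~\cite{Dancer08,Dancer13} and Dancer and Farina~\cite{DF} treated nonlinearities for which a blow-up leads to the equation $-\Delta U=e^U$. A general $f$ has no such limit equation. In this generality Figalli and Zhang~\cite{FZ} proved that, for $3\le n\le 9$ and under a quantitative supercriticality condition, solutions of bounded index are uniformly bounded in \emph{convex} domains. Recently, star-shaped domains of class $C^3$ were covered in Ref.~\cite{Star}. For strictly convex planar domains see Ref.~\cite{Kumagai}. These works leave open the question of which nonlinearities admit such a bound in a general domain, and of how the bound depends on the domain and on the index.

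We answer this question for convex nonlinearities. Let $3\le n\le9$ and $0\le a<M=\sup u$. We prove in Theorem~\ref{ThMain} that, if $f$ is convex and $0<f\le\ell f'$ on $[a,M]$, then
\begin{equation}\label{EqMain}
M\le a+C_n\,\ell\,\big(1+\ind(u)\big),
\end{equation}
where $C_n$ depends only on the dimension. For the exponential this reads
$$\|u\|_{L^\infty(\Omega)}\le C_n\big(1+\ind(u)\big)$$
for all $\Omega$ and all $\lambda$. Neither the linear growth nor the range of dimensions can be improved. For a positive, nondecreasing and convex $f$ we obtain a characterization (Theorem~\ref{ThChar}): solutions of bounded index are bounded in every domain exactly when
\begin{equation}\label{EqRapid}
\lim_{t\to+\infty}\frac{tf'(t)}{f(t)}=+\infty.
\end{equation}
Condition~\eqref{EqRapid} does not involve $f''$, and it allows $f$ to be affine on infinitely many intervals. Our result does not contain that of Ref.~\cite{FZ} for powers in convex domains, which by Theorem~\ref{ThChar} has no counterpart uniform in $\lambda$ in an annulus. We also do not decide whether the theorem of Ref.~\cite{CFRS} on stable solutions extends to irregular domains for every convex $f$ of polynomial growth.

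The difficulty is that the test function of Ref.~\cite{CFRS}, built on $x\cdot\nabla u$, does not vanish on $\partial\Omega$, and there is no boundary regularity to compensate for this. We therefore keep only the top levels of $u$. They define a subsolution on the whole of $\R^n$, and the classical ground state substitution transfers the bound on the index to it. In this operation the equation becomes an inequality, and the potential is multiplied by a factor $\theta<1$.

To handle the inequality, we replace $-x\cdot\nabla u$ by a nonlocal quantity, obtained by factorizing the Laplacian with the Dirichlet-to-Neumann operator of the ball. The chain rule is then replaced by a convexity inequality of the type of C\'ordoba and C\'ordoba~\cite{CC}, and we recover the constant $(n-2)(10-n)/4$ of Ref.~\cite{CFRS}. To absorb the factor $\theta$, we prove a reverse H\"older inequality, using a test function modelled on the $P$-function of Weinberger~\cite{Weinberger}.

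The paper has the following plan. Section~\ref{SecFrame} introduces the class of subsolutions and a Morrey estimate for their potentials. Section~\ref{SecFact} is devoted to the factorization of the Laplacian. In Section~\ref{SecSub} we estimate subsolutions on stable annuli (Subsection~\ref{SubThree}) and then sum over all scales (Subsection~\ref{SubPoint}). In Section~\ref{SecMain} we prove~\eqref{EqMain} and its consequences. Section~\ref{SecMosco} deals with varying domains. The reverse H\"older inequality is proved in Appendix~\ref{AppRH}, and the examples showing optimality are given in Appendix~\ref{AppEx}.

\section{Functional framework and notation}\label{SecFrame}

Throughout, $n\ge3$ and $N=n-2$. The letter $C$ denotes positive constants depending only on $n$.

\subsection{Solutions and their Morse index}

Let $\Omega\subset\R^n$ be a nonempty bounded open set, $f\in C^1(\R)$ and $\lambda\ge0$. Elements of $H^1_0(\Omega)$ are extended by zero to $\R^n$.

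\begin{definition}[Solution, Morse index]
A solution of~\eqref{EqG} is a function $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ such that
\begin{equation}\label{EqVF}
\forall\varphi\in H^1_0(\Omega)\qquad\int_\Omega\nabla u\cdot\nabla\varphi\dx=\lambda\int_\Omega f(u)\varphi\dx.
\end{equation}
Its Morse index $\ind(u)$ is the largest dimension of a subspace of $H^1_0(\Omega)$ on which
$$Q_u(\varphi)=\int_\Omega\big(|\nabla\varphi|^2-\lambda f'(u)\varphi^2\big)\dx$$
is negative definite.
\end{definition}

A solution is continuous inside $\Omega$, by interior regularity. Since $H^1_0(\Omega)$ is compactly embedded in $L^2(\Omega)$, the form $Q_u$ has eigenvalues $\mu_1\le\mu_2\le\cdots$ tending to $+\infty$, and $\ind(u)$ is the number of negative ones.

\subsection{Admissible subsolutions}

\begin{definition}[Admissible subsolution]\label{DefAdm}
Let $k<M$ and let $g\in C^1([k,M])$ be positive, nondecreasing and convex. A function $v\in H^1_{loc}(\R^n)$ with values in $[k,M]$ is an admissible subsolution for $g$ if $-\Delta v\le g(v)$ in $\mathcal D'(\R^n)$. We then write
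$$h=g(v),\qquad W=g'(v)\,\mathbf 1_{\{v>k\}}.$$
\end{definition}

Both $h$ and $W$ are bounded and nonnegative, $\nabla h=W\nabla v$, and
\begin{equation}\label{EqConv}
h(x)-h(y)\le W(x)\big(v(x)-v(y)\big)\quad\hbox{for all }x,y.
\end{equation}
Indeed, \eqref{EqConv} follows from the convexity of $g$ if $v(x)>k$ and from its monotonicity if $v(x)=k$. The class is invariant under scaling: $v(x_0+r\,\cdot)$ is admissible for $r^2g$.

For $\frac12\le\theta\le1$ and a bounded open set $O$, we denote by $m_\theta(O)$ the largest dimension of a subspace of $C_c^\infty(O)$ on which
$$q_\theta(\eta)=\int_{\R^n}\big(|\nabla\eta|^2-\theta W\eta^2\big)\dx$$
is negative definite. If $O_i\subset O$ are pairwise disjoint, then
\begin{equation}\label{EqAdd}
\sum_i m_\theta(O_i)\le m_\theta(O).
\end{equation}
We call $O$ \emph{$\theta$-stable} if $m_\theta(O)=0$. In this case $q_\theta\ge0$ on $H^1_0(O)$, and $O$ is also stable for all smaller values of $\theta$.

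\subsection{Morrey estimate of the potential}

The next lemma is a simple instance of the lower bounds for the number of negative eigenvalues due to Grigor'yan, Netrusov and Yau~\cite{GNY}. We include a direct proof. For a cube $K$, we denote by $3K$ the concentric open cube which is three times larger.

\begin{lemma}\label{LemMorrey}
For every admissible subsolution and every cube $K$ of side $s$,
$$\int_K W\dx\le Cs^{N}\big(1+m_\theta(3K)\big).$$
\end{lemma}
\begin{proof}
Call a dyadic subcube $K'$ of $K$ good if $3K'$ is $\theta$-stable. If $K'$ is good and has side $s'$, a cut-off function gives $\int_{K'}W\dx\le C(s')^N$. Hence we may suppose that $K$ is not good.

As $W$ is bounded, all small enough cubes are good, so the maximal good cubes form a partition of $K$. In a given generation the cubes $3K'$ split into $3^n$ disjoint families. By~\eqref{EqAdd}, at most $3^nm_\theta(3K)$ cubes of this generation are not good. Thus each generation contains at most $6^nm_\theta(3K)$ maximal good cubes, and
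$$\int_KW\dx\le Cm_\theta(3K)\sum_{i\ge1}(2^{-i}s)^N.$$
The series converges since $N\ge1$.
\end{proof}

\section{Remarks on the Laplacian in logarithmic polar coordinates}\label{SecFact}

We write $x=e^{-t}\omega$, with $t\in\R$ and $\omega$ in the unit sphere $S$, which carries its normalized surface measure. In this section and in Subsection~\ref{SubThree}, integrals with no indicated measure, and the gradients in them, are taken on the cylinder $\R\times S$. A bar denotes the mean over $S$. We set
$$I_j=\,]j,j+1[\,\times S,\qquad\mathcal R(s,s')=\{x\in\R^n\,|\;e^{-s'}<|x|<e^{-s}\}.$$

Let $\Lambda$ be the Dirichlet-to-Neumann operator of the unit ball. It multiplies spherical harmonics of degree $d$ by $d$, so that $-\Delta_S=\Lambda(\Lambda+N)$. For $s>0$, the value of $e^{-s\Lambda}\phi$ at $\omega$ is that of the harmonic extension of $\phi$ at $e^{-s}\omega$. Thus $e^{-s\Lambda}$ has a smooth, symmetric and positive kernel of mass one. Put
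$$D=\Lambda+\partial_t,\qquad D^*=\Lambda-\partial_t,\qquad(\mathcal T_s\phi)(t)=e^{-s\Lambda}\phi(t-s).$$
For $\phi\in H^1_{loc}(\R\times S)$ we have $(\phi-\mathcal T_s\phi)/s\to D\phi$ in $L^2_{loc}$ as $s\to0^+$. Moreover,
\begin{equation}\label{EqFact}
-|x|^2\Delta=-\partial_t^2+N\partial_t-\Delta_S=(D^*+N)D.
\end{equation}

For an admissible subsolution we define
$$A=e^{-2t}h,\qquad V=e^{-2t}W,\qquad P(t)=\int_0^{+\infty}e^{-s(\Lambda+N)}A(t+s)\ds\ge0.$$
The mean $p=\overline P$ of the last function satisfies
\begin{equation}\label{Eqp}
p(t)=\int_0^{+\infty}e^{-Ns}\overline A(t+s)\ds,\qquad p(t+s)\le e^{Ns}p(t)\quad(s\ge0).
\end{equation}
For an integer $j$ we write $p_j=p(j)$. If $v$ is a radial solution, then $P=-x\cdot\nabla v$. The next proposition shows that $P$ can take the place of this function in general.

\begin{proposition}\label{PropP}
For every admissible subsolution the following holds.
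\begin{enumerate}
\item[(i)] $P\in H^1_{loc}(\R\times S)$, $(D^*+N)P=A$, and
$\|P\|_{H^1(I_j)}\le C\|A\|_{L^2(]j,j+2[\times S)}+Cp_j$.
\item[(ii)] $Dv\le P$ and $(D+2)A\le VP$ almost everywhere.
\item[(iii)] For every Lipschitz function $\zeta=\zeta(t)$ with compact support,
\begin{equation}\label{EqLower}
\int V(\zeta P)^2\ge\int|\nabla(\zeta P)|^2+\int\big(2N\zeta^2-(N-2)\zeta\zeta'-\zeta'^2\big)P^2.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
(i) On $I_j$ the function $P$ is the sum of the contributions of $A\mathbf 1_{\{j<t<j+2\}}$ and of $A\mathbf 1_{\{t\ge j+2\}}$. After a Fourier transform in $t$ and an expansion in spherical harmonics, the first one is given by the multiplier $(d+N-i\tau)^{-1}$, which maps $L^2$ into $H^1$. The second one equals $e^{-(j+2-t)(\Lambda+N)}P(j+2)$. It is annihilated by $D^*+N$. Since $1\le j+2-t\le2$, its $C^1$ norm on $I_j$ is at most $Cp_{j+2}\le Cp_j$.

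(ii) By~\eqref{EqFact}, the inequality $-\Delta v\le h$ gives
\begin{equation}\label{EqWeakCyl}
\int v\,D^*(D+N)\Psi\le\int A\Psi
\end{equation}
for all $0\le\Psi\in C_c^\infty(\R\times S)$. Given $0\le\phi\in C_c^\infty(\R\times S)$, set $\Psi=\int_0^{+\infty}e^{-Ns}\mathcal T_s\phi\ds$. This function is smooth and nonnegative, and $(D+N)\Psi=\phi$. It vanishes for $t$ near $-\infty$ and is $O(e^{-Nt})$, with all its derivatives, as $t\to+\infty$. Since $v$ and $A$ are bounded on its support, a truncation in $t$ shows that~\eqref{EqWeakCyl} holds for it. Therefore
$$\int\phi\,Dv=\int v\,D^*\phi\le\int A\Psi=\int P\phi,$$
and $Dv\le P$. Next, we average~\eqref{EqConv} in $y$ with the kernel of $\mathcal T_s$ and find
$$h-\mathcal T_sh\le W(v-\mathcal T_sv).$$
Dividing by $s$ and letting $s\to0$, we obtain $Dh\le W\,Dv\le WP$. It remains to notice that $(D+2)A=e^{-2t}Dh$.

(iii) We multiply $(D+2)A\le VP$ by $\zeta^2P\ge0$ and use (i):
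$$\int V(\zeta P)^2\ge\int A\,(D^*+2)(\zeta^2P)=\int(D^*+N)P\cdot(D^*+2)(\zeta^2P).$$
Expand $P$ in an orthonormal basis of real spherical harmonics. A coefficient $y(t)$ of degree $d$ contributes
\begin{multline*}
\int_\R\big((d+N)y-y'\big)\big((d+2)\zeta^2y-(\zeta^2y)'\big)\dt\\
=\int_\R\Big(\big((\zeta y)'\big)^2+\big[(d+N)(d+2)\zeta^2-(N-2)\zeta\zeta'-\zeta'^2\big]y^2\Big)\dt.
\end{multline*}
Here we used $y'(\zeta^2y)'=((\zeta y)')^2-\zeta'^2y^2$ and
$$\int_\R y(\zeta^2y)'\dt=-\int_\R\zeta^2yy'\dt=\int_\R\zeta\zeta'y^2\dt.$$
Now $(d+N)(d+2)\ge d(d+N)+2N$, and $d(d+N)$ is the corresponding eigenvalue of $-\Delta_S$. Summing the contributions gives~\eqref{EqLower}.
\end{proof}

\section{Estimates for admissible subsolutions}\label{SecSub}

\subsection{$L^2$ regularity and decay on stable annuli}\label{SubThree}

For $\theta=1$ the gradient term in~\eqref{EqLower} cancels the one in the stability inequality. For $\theta<1$ a small multiple of it is left over, and we control it by the following result, proved in Appendix~\ref{AppRH}.

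\begin{theorem}[Reverse H\"older inequality]\label{ThRH}
Let $n\ge3$ and $\theta_0=1-\frac{n-1}{2n^2}$. If $v$ is an admissible subsolution and the ball $B_r(y)$ is $\theta_0$-stable, then
$$\|h\|_{L^2(B_{r/2}(y))}\le Cr^{-n/2}\|h\|_{L^1(B_r(y))}.$$
\end{theorem}

The restriction $n\le9$ is used only in the next statement.

\begin{theorem}[Three scales inequality]\label{ThThree}
Let $3\le n\le9$. There exist $\theta\in[\theta_0,1[$ and an integer $T\ge3$, depending only on $n$, such that for every admissible subsolution
$$p_j\le\tfrac14\big(p_{j-T}+p_{j+T}\big)$$
whenever the annulus $\mathcal R(j-T,j+T+4)$ is $\theta$-stable.
\end{theorem}
\begin{proof}
By scaling we take $j=0$. The constants below depend neither on $\theta\ge\theta_0$ nor on $T$.

Let $-T+1\le i\le T+1$. We cover $\mathcal R(i,i+2)$ by at most $C$ balls of radius comparable to $e^{-i}$ whose doubles lie in $\mathcal R(i-1,i+3)$. Theorem~\ref{ThRH} and~\eqref{Eqp} give
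$$\|A\|_{L^2(]i,i+2[\times S)}\le C\|A\|_{L^1(]i-1,i+3[\times S)}\le Cp_{i-1}.$$
Hence, by Proposition~\ref{PropP}(i),
\begin{equation}\label{EqH1}
\|P\|_{H^1(I_i)}\le Cp_{i-1},\qquad -T+1\le i\le T+1.
\end{equation}

Let $\chi$ be equal to $1$ on $[-T+2,T+1]$, to $0$ outside $]-T+1,T+2[$, and affine on the two remaining intervals. Set $\zeta=\chi e^{-|t|/10}$. The inequality $q_\theta(|x|^{-N/2}\zeta P)\ge0$ reads
$$\theta\int V(\zeta P)^2\le\int\Big(|\nabla(\zeta P)|^2+\frac{N^2}4(\zeta P)^2\Big).$$
Together with~\eqref{EqLower}, it yields
\begin{equation}\label{EqKey}
\int\Big[\Big(2N-\frac{N^2}4\Big)\zeta^2-(N-2)\zeta\zeta'-\zeta'^2\Big]P^2\le C(1-\theta)\|\zeta P\|^2_{H^1(\R\times S)}.
\end{equation}
For $1\le N\le7$ we have $2N-N^2/4\ge7/4$ and $|N-2|\le5$. Where $\chi=1$, the bracket is therefore at least $(\frac74-\frac12-\frac1{100})\zeta^2\ge\zeta^2$. Let us denote
$$\Sigma=\sum_{i=-T}^Te^{-|i|/5}p_i^2,\qquad\beta=e^{-T/5}\big(p_{-T}^2+p_T^2\big).$$
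By~\eqref{EqH1}, the right-hand side of~\eqref{EqKey} is at most $C(1-\theta)\Sigma$, and the contributions of $I_{-T+1}$ and $I_{T+1}$ to the left-hand side are at most $C\beta$ in absolute value. As $p^2\le\overline{P^2}$, we find
$$\int_{-T+2}^{T+1}e^{-|t|/5}p(t)^2\dt\le C\beta+C(1-\theta)\Sigma.$$
By~\eqref{Eqp}, we have $p_i\le Cp_{-T}$ for $-T\le i\le-T+2$, and $p_i^2\le C\int_{i-1}^ip^2\dt$ for the other indices. Consequently,
$$\Sigma\le C\beta+C(1-\theta)\Sigma.$$
We fix $\theta$ so that the last term is at most $\Sigma/2$. Then $p_0^2\le\Sigma\le C\beta$, and it suffices to take $T$ large.
\end{proof}

\subsection{Pointwise estimate}\label{SubPoint}

From now on, $\theta$ and $T$ are those of Theorem~\ref{ThThree}, and $B_e$ is the ball of radius $e$ centered at the origin.

\begin{theorem}\label{ThPoint}
Let $3\le n\le9$ and let $v$ be an admissible subsolution which is continuous at the origin. Suppose that $g'(k)=1$ and $g\le\ell g'$ on $[k,M]$. Then
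$$v(0)-k\le C\ell\big(1+m_\theta(B_e)\big).$$
\end{theorem}
\begin{proof}
Let $m=m_\theta(B_e)$ and $m_i=m_\theta(\mathcal R(i-1,i+2))$ for $i\ge0$. By~\eqref{EqAdd}, $\sum_im_i\le3m$. The assumptions on $g$ give $h\le\ell(1+W)$, hence $A\le\ell(1+V)$ for $t\ge0$. We cover $\mathcal R(i,i+1)$ by at most $C$ cubes of side comparable to $e^{-i}$ whose triples lie in $\mathcal R(i-1,i+2)$. Lemma~\ref{LemMorrey} shows that $\|A\|_{L^1(I_i)}\le C\ell(1+m_i)$. Thus, for $j\ge0$,
$$p_j\le C\ell\sum_{i\ge j}e^{-N(i-j)}(1+m_i),$$
and for every finite set $J$ of nonnegative integers
\begin{equation}\label{EqBad}
\sum_{j\in J}p_j\le C\ell\,(\#J+m).
\end{equation}

Let $J$ consist of the integers $0\le j<T$ and of those $j\ge T$ for which $\mathcal R(j-T,j+T+4)$ is not $\theta$-stable. These annuli split into $2T+4$ disjoint families, so $\#J\le T+(2T+4)m$. The sum $\sigma=\sum_{j\ge0}p_j$ is finite, because $p_j\le e^{-2j}\sup h$. Using~\eqref{EqBad} on $J$ and Theorem~\ref{ThThree} outside $J$, we obtain $\sigma\le C\ell(1+m)+\sigma/2$, that is,
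\begin{equation}\label{EqSum}
\sigma\le C\ell(1+m).
\end{equation}

Since $\Lambda v$ has mean zero, Proposition~\ref{PropP}(ii) gives $\overline v{}'\le p$. Moreover, $\overline v(t)$ tends to the value $v(0)$ of $v$ at the origin as $t\to+\infty$. Therefore, for $0<t<1$,
$$v(0)-\overline v(t)\le\int_0^{+\infty}p(s)\ds\le C\sigma.$$
Finally, $g'\ge1$ implies $v-k\le h$, whence $\int_0^1(\overline v-k)\dt\le Cp_0\le C\sigma$. We conclude by~\eqref{EqSum}.
\end{proof}

\section{A priori bounds in arbitrary open sets}\label{SecMain}

We are now able to prove~\eqref{EqMain}. The sign, the monotonicity and the convexity of $f$ are restricted only on $[a,M]$, and $u$ may change sign.

\begin{theorem}\label{ThMain}
Let $3\le n\le9$. There is a constant $C_n$, depending only on $n$, with the following property. Let $\Omega\subset\R^n$ be a bounded open set, $u$ a solution of~\eqref{EqG}, and $0\le a<M=\sup_\Omega u$. If $f$ is convex on $[a,M]$ and $0<f\le\ell f'$ on $[a,M]$ for some $\ell>0$, then
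$$M\le a+C_n\,\ell\,\big(1+\ind(u)\big).$$
\end{theorem}
\begin{proof}
Set $\eps=(1-\theta)/4$, $b=M-a$ and $k=M-\eps b$. If $\ell>\eps b$, the estimate holds as soon as $C_n\ge1/\eps$. So let $\ell\le\eps b$. We place the origin at a point of $\Omega$ where $u>M-\eps b/2$. A dilation does not change the index, and it allows us to suppose that $\lambda f'(k)=1$. We then write $f$ for $\lambda f$, which does not change $\ell$.

\textbf{The subsolution.} Let $v=\max(u,k)$ and $g=f|_{[k,M]}$. For $0\le\eta\in C_c^\infty(\R^n)$ and $\delta>0$, put $\chi_\delta=\min\big((u-k)^+/\delta,1\big)$. Taking $\varphi=\chi_\delta\eta\in H^1_0(\Omega)$ in~\eqref{EqVF} and using $\nabla u\cdot\nabla\chi_\delta\ge0$, we get
$$\int_{\R^n}\chi_\delta\nabla u\cdot\nabla\eta\dx\le\int_{\R^n}g(v)\eta\dx.$$
Letting $\delta\to0$, we see that $v$ is an admissible subsolution for $g$, with $W=f'(u)\mathbf 1_{\{u>k\}}$.

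\textbf{Its index.} Let $w=(u-a)^+\in H^1_0(\Omega)$, so that $0\le w\le b$. For any $\eta\in C_c^\infty(B_e)$, the functions $w\eta$ and $w\eta^2$ belong to $H^1_0(\Omega)$. We have
$$|\nabla(w\eta)|^2=\nabla u\cdot\nabla(w\eta^2)+w^2|\nabla\eta|^2.$$
Hence~\eqref{EqVF} and the bound $f\le\ell f'$ give
\begin{align*}
Q_u(w\eta)&=\int_\Omega w^2|\nabla\eta|^2\dx-\int_\Omega w\big(wf'(u)-f(u)\big)\eta^2\dx\\
&\le b^2\int_{\R^n}|\nabla\eta|^2\dx-\int_\Omega w(w-\ell)f'(u)\eta^2\dx.
\end{align*}
On $\{u>k\}$ we have $w(w-\ell)\ge(1-\eps)(1-2\eps)b^2\ge(1-3\eps)b^2$. On $\{a<u\le k\}$ we have $0<f'(u)\le1$ and $w(w-\ell)\ge-\eps^2b^2/4$. In addition, $\|\eta\|_{L^2}\le e\|\nabla\eta\|_{L^2}$ by the Poincar\'e inequality in $B_e$, and $e^2\eps^2/4\le\eps$. Therefore
$$Q_u(w\eta)\le b^2\int_{\R^n}\big((1+\eps)|\nabla\eta|^2-(1-3\eps)W\eta^2\big)\dx\le(1+\eps)b^2q_\theta(\eta),$$
since $\theta(1+\eps)\le\theta+\eps=1-3\eps$. If $q_\theta$ is negative definite on a subspace of $C_c^\infty(B_e)$, then $\eta\mapsto w\eta$ is injective on this subspace and $Q_u$ is negative definite on its image. Thus $m_\theta(B_e)\le\ind(u)$.

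Theorem~\ref{ThPoint} now yields $\eps b/2\le v(0)-k\le C\ell(1+\ind(u))$, as required.
\end{proof}

\begin{remark}
The theorem holds with the same constant for $-\Delta u+c(x)u=\lambda f(u)$, for any $0\le c\in L^\infty(\Omega)$, if $\int_\Omega c\varphi^2\dx$ is added to $Q_u$. Indeed, $v$ is still a subsolution, and the new term $\int_\Omega c\,w(w-u)\eta^2\dx$ in $Q_u(w\eta)$ is nonpositive.
\end{remark}

\begin{corollary}\label{CorEx}
Let $3\le n\le9$ and let $u$ solve~\eqref{EqG} in a bounded open set.
\begin{enumerate}
\item[(i)] If $f(t)=e^t$ or $f(t)=\sinh t$, then $\|u\|_{L^\infty(\Omega)}\le C_n(1+\ind(u))$.
\item[(ii)] If $u\ge0$ and $f(t)=\exp(t^q)$ for $t\ge0$, with $q\ge1$, then $\|u\|^q_{L^\infty(\Omega)}\le2^qq^{-1}C_n(1+\ind(u))$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i) take $\ell=1$ and let $a\to0$. For the exponential $u\ge0$, and for $\sinh$ we apply the estimate to $u$ and to $-u$. For (ii) take $a=M/2$ and $\ell=q^{-1}(M/2)^{1-q}$.
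\end{proof}

We show in Appendix~\ref{AppEx} that the bound for $e^t$ has the optimal order, and that no bound by the index holds for $n=2$ or $n\ge10$. In the rest of the paper we consider the following class.

\begin{assumption}\label{Ass}
The function $f\in C^1(\R)$ is positive, and it is nondecreasing and convex on $[0,+\infty[$.
\end{assumption}

All solutions are then nonnegative, by the weak maximum principle.

\begin{theorem}\label{ThChar}
Let $3\le n\le9$. Under Assumption~\ref{Ass}, the following statements are equivalent.
\begin{enumerate}
\item[(a)] Condition~\eqref{EqRapid} holds.
\item[(b)] For every $m\in\N$ there is a constant, depending only on $n$, $f$ and $m$, which bounds all solutions of~\eqref{EqG} of index at most $m$, for all $\lambda$ and all bounded open sets $\Omega$.
\item[(c)] In the annulus $\{1<|x|<2\}$, for every $m\in\N$, the solutions of index at most $m$ are bounded uniformly in $\lambda$.
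\end{enumerate}
More precisely, every solution with $M=\sup u>0$ satisfies
\begin{equation}\label{EqInf}
\min_{M/2\le t\le M}\frac{tf'(t)}{f(t)}\le2C_n\big(1+\ind(u)\big).
\end{equation}
\end{theorem}
\begin{proof}
If the minimum $\rho$ in~\eqref{EqInf} is positive, we apply Theorem~\ref{ThMain} with $a=M/2$ and $\ell=M/\rho$. This proves~\eqref{EqInf}, and thus (a) implies (b). Clearly (b) implies (c).

If (a) fails, there are $\Pi\ge1$ and $M_i\to+\infty$ such that $M_if'(M_i)\le\Pi f(M_i)$. Proposition~\ref{PropAnn} of Appendix~\ref{AppEx} then provides solutions in the annulus with maximum $M_i$ and bounded index, so (c) fails.
\end{proof}

Under Assumption~\ref{Ass} and~\eqref{EqRapid} there is $c_f>0$ such that $f(t)\ge c_ft$ for $t\ge0$. Let $\lambda_j(\Omega)$ be the eigenvalues of the Dirichlet Laplacian. Testing~\eqref{EqVF} with a nonnegative first eigenfunction, we see that solutions exist only if
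\begin{equation}\label{EqLam}
\lambda\le\lambda_1(\Omega)/c_f.
\end{equation}
Bounds by the index are a known way to find singular points on a branch of solutions~\cite{Dancer08,FZ}. We can now do this in any open set.

\begin{corollary}\label{CorDeg}
Let $3\le n\le9$, let $\Omega$ be a bounded open set, and let $f$ satisfy Assumption~\ref{Ass} and~\eqref{EqRapid}. Let $\mathcal C\subset[0,+\infty[\times L^\infty(\Omega)$ be the connected component of the set of solutions which contains $(0,0)$. For every $j\ge1$, the set $\mathcal C$ contains a solution $u_j$ with $\mu_j=0$. Moreover, $\|u_j\|_{L^\infty(\Omega)}$ tends to $+\infty$ with $j$ and is bounded by a constant depending only on $n$, $f$ and $j$.
\end{corollary}
\begin{proof}
The inverse $G$ of the Dirichlet Laplacian $-\Delta$ is compact on $L^\infty(\Omega)$. Indeed, it is compact on $L^2(\Omega)$, the heat semigroup $e^{s\Delta}$ maps $L^2(\Omega)$ into $L^\infty(\Omega)$, and $G-e^{s\Delta}G=\int_0^se^{t\Delta}\dt$ has norm at most $s$ on $L^\infty(\Omega)$. Thus~\eqref{EqG} is the fixed point equation of the compact map $(\lambda,u)\mapsto\lambda Gf(u)$, which vanishes for $\lambda=0$. For such a map $\mathcal C$ is unbounded~\cite[Theorem~3.2]{Rab}.

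By~\eqref{EqLam} and Theorem~\ref{ThChar}, the index is unbounded on $\mathcal C$. Hence the continuous function $\mu_j$, which is positive at $(0,0)$, takes a negative value on $\mathcal C$. It therefore vanishes at some solution $u_j$. Then $\ind(u_j)\le j-1$, which gives the upper bound. On the other hand, $\lambda f'(\sup u_j)\ge\lambda_j(\Omega)\to+\infty$ by the min-max principle.
\end{proof}

\section{Approximation of the domain and Mosco convergence}\label{SecMosco}

An $L^\infty$ estimate which is uniform in the domain allows one to pass to the limit in a nonlinear problem on varying domains. This scheme is used in Ref.~\cite{DRT} for the Westervelt equation on prefractal uniform domains. Here no uniform geometric condition is needed.

\begin{definition}[Mosco convergence~\cite{Mosco}]
Let $\Omega_i$ and $\Omega$ be nonempty open subsets of a ball $B$. The spaces $H^1_0(\Omega_i)$ converge to $H^1_0(\Omega)$ in the sense of Mosco if
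\begin{enumerate}
\item every $\varphi\in H^1_0(\Omega)$ is the strong limit in $H^1_0(B)$ of functions $\varphi_i\in H^1_0(\Omega_i)$;
\item every weak limit in $H^1_0(B)$ of a subsequence of functions $\varphi_i\in H^1_0(\Omega_i)$ lies in $H^1_0(\Omega)$.
\end{enumerate}
\end{definition}

This holds, for instance, for an increasing sequence of prefractal polyhedra with union $\Omega$.

\begin{theorem}
Let $3\le n\le9$ and let $f$ satisfy Assumption~\ref{Ass} and~\eqref{EqRapid}. Suppose that $H^1_0(\Omega_i)$ converges to $H^1_0(\Omega)$ in the sense of Mosco. Let $u_i$ solve~\eqref{EqG} in $\Omega_i$ with parameter $\lambda^{(i)}$ and $\ind(u_i)\le m$. Then, along a subsequence, $\lambda^{(i)}\to\lambda$ and $u_i\to u$ strongly in $H^1_0(B)$, where $u$ solves~\eqref{EqG} in $\Omega$ and $\ind(u)\le m$.
\end{theorem}
\begin{proof}
The first Mosco condition bounds $\lambda_1(\Omega_i)$, hence $\lambda^{(i)}$ by~\eqref{EqLam}. By Theorem~\ref{ThChar} the functions $u_i$ are bounded in $L^\infty(B)$, and then in $H^1_0(B)$ by~\eqref{EqVF}. Along a subsequence, $\lambda^{(i)}\to\lambda$ and $u_i\to u$ weakly in $H^1_0(B)$ and almost everywhere. By the second condition, $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$.

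The functions $f(u_i)$ and $f'(u_i)$ are uniformly bounded and converge almost everywhere. With the test functions $\varphi_i$ of the first condition we can thus pass to the limit in~\eqref{EqVF}. The convergence is strong, because
$$\int_B|\nabla u_i|^2\dx=\lambda^{(i)}\int_Bf(u_i)u_i\dx\longrightarrow\lambda\int_Bf(u)u\dx=\int_B|\nabla u|^2\dx.$$
Finally, suppose that the matrix of $Q_u$ on some $m+1$ functions is negative definite. Then so is the matrix of $Q_{u_i}$ on their approximations for large $i$, which contradicts $\ind(u_i)\le m$.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{ThRH}}\label{AppRH}

By scaling we work in the unit ball $B_1$. All integrals in this appendix are over $\R^n$.

\textbf{Auxiliary functions.} For a parameter $\kappa\ge1$ we set $\widehat W=W+\kappa$ and
$$Z=\frac{g'(v)}{g'(v)+\kappa}\nabla v,\qquad F=\frac{g(k)^2}{2\kappa}+\int_k^v\frac{g(s)g'(s)}{g'(s)+\kappa}\ds.$$
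Since $\nabla v=0$ almost everywhere on $\{v=k\}$ and $g'$ is nonnegative and nondecreasing,
\begin{equation}\label{EqZF}
\nabla h=\widehat WZ,\qquad\nabla F=hZ,\qquad\frac{h^2}{2\widehat W}\le F\le\frac{h^2}{2\kappa}.
\end{equation}
We also have
\begin{equation}\label{EqDivZ}
-\operatorname{div}Z\le h.
\end{equation}
To see this, test $-\Delta v\le h$ with $\Gamma(v)\eta$, where $0\le\eta\in C_c^\infty(\R^n)$ and $\Gamma$ is smooth and nondecreasing with values in $[0,1]$. This gives $\int\Gamma(v)\nabla v\cdot\nabla\eta\le\int h\eta$. It remains to let $\Gamma$ tend uniformly to $g'/(g'+\kappa)$.

Fix cut-off functions $\zeta\in C_c^\infty(B_{3/4})$ and $\xi\in C_c^\infty(B_1)$ with values in $[0,1]$, such that $\zeta=1$ on $B_{1/2}$ and $\xi=1$ on $B_{3/4}$. Let $U$ be the Newtonian potential of $\zeta h$, so that $-\Delta U=\zeta h$. We introduce
$$H=\int\zeta^2h^2,\qquad X=\int\widehat W\xi^2|\nabla U|^2,\qquad R=\int\widehat W|\xi\nabla U-\zeta Z|^2,$$
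$$L=\|h\|_{L^2(B_1)},\qquad\mathcal E=\sqrt\kappa\,\|\nabla U\|_{L^2}+\frac L{\sqrt\kappa}.$$
All these quantities are finite. Our aim is to show that $H\le C\mathcal E^2$.

\textbf{Lower bound for $X$.} By~\eqref{EqZF},
$$R=X-2\int\zeta\nabla h\cdot\nabla U+\int\zeta^2Z\cdot\nabla h.$$
Since $L\|\nabla U\|_{L^2}\le\mathcal E^2$, the first integral satisfies
$$\int\zeta\nabla h\cdot\nabla U=H-\int h\nabla\zeta\cdot\nabla U\ge H-C\mathcal E^2.$$
For the second one we use~\eqref{EqDivZ} and~\eqref{EqZF}:
$$\int\zeta^2Z\cdot\nabla h=\int Z\cdot\nabla(\zeta^2h)+\int F\Delta(\zeta^2)\le H+C\mathcal E^2.$$
Consequently,
\begin{equation}\label{EqXlow}
H+R\le X+C\mathcal E^2.
\end{equation}

\textbf{Upper bound for $X$.} Consider
$$\psi=\Big(|\nabla U|^2+\frac2n\zeta^2F\Big)^{1/2},\qquad E=\nabla^2U+\frac{\zeta h}n\,\mathrm{Id}.$$
As $F$ is bounded below by a positive constant, $\psi$ is the Euclidean norm of a vector with components in $H^1_{loc}$, so $\psi\in H^1_{loc}$. The matrix $E$ is symmetric with zero trace, and $\int|\nabla^2U|^2=H$. Hence
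$$|E\nabla U|^2\le\frac{n-1}n|E|^2|\nabla U|^2,\qquad\int|E|^2=\frac{n-1}nH.$$
Differentiating $\psi^2$, we find
$$\psi\nabla\psi=E\nabla U-\frac{\zeta h}n\big(\xi\nabla U-\zeta Z\big)+\frac2nF\zeta\nabla\zeta.$$
We have $|\nabla U|\le\psi$ and $\zeta\sqrt{2F/n}\le\psi$. By~\eqref{EqZF}, the latter inequality gives $\zeta h\le\psi(n\widehat W)^{1/2}$. Since $\nabla\psi=0$ almost everywhere on $\{\psi=0\}$, it follows that
$$|\nabla\psi|\le\sqrt{\frac{n-1}n}\,|E|+\sqrt{\frac{\widehat W}n}\,|\xi\nabla U-\zeta Z|+\frac{h|\nabla\zeta|}{\sqrt\kappa}.$$
Where $\nabla\xi\ne0$ we have $\psi=|\nabla U|$. Thus, by the Cauchy--Schwarz inequality,
$$\|\nabla(\xi\psi)\|_{L^2}\le\frac{n-1}n\sqrt H+\sqrt{\frac Rn}+C\mathcal E\le\sqrt{\gamma(H+R)}+C\mathcal E,$$
where
$$\gamma=\frac{(n-1)^2}{n^2}+\frac1n=1-\frac{n-1}{n^2}<\theta_0.$$
The stability of $B_1$, applied to $\xi\psi$, gives $X\le\theta_0^{-1}\|\nabla(\xi\psi)\|_{L^2}^2+\mathcal E^2$. Combining this with~\eqref{EqXlow}, we obtain
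$$\sqrt{H+R}\le\sqrt{\gamma/\theta_0}\,\sqrt{H+R}+C\mathcal E,$$
and therefore $H\le C\mathcal E^2$.

\textbf{Absorption.} By the Sobolev and H\"older inequalities,
$$\|\nabla U\|_{L^2}\le C\|\zeta h\|_{L^{2n/(n+2)}}\le C\|h\|_{L^1(B_1)}^{2/n}L^{1-2/n}.$$
Given $\delta>0$, we choose $\kappa$ large and apply Young's inequality to find
$$\|h\|_{L^2(B_{1/2})}\le\delta\|h\|_{L^2(B_1)}+C_\delta\|h\|_{L^1(B_1)}.$$
Every ball $B_\rho(y)\subset B_1$ is $\theta_0$-stable, so by scaling
\begin{equation}\label{EqAbs}
\rho^{n/2}\|h\|_{L^2(B_{\rho/2}(y))}\le\delta\rho^{n/2}\|h\|_{L^2(B_\rho(y))}+C_\delta\|h\|_{L^1(B_1)}.
\end{equation}
We finish with the covering argument of Simon~\cite{Simon}. Let $\Theta$ be the supremum of the left-hand side of~\eqref{EqAbs} over all these balls. It is finite because $h$ is bounded. Cover $B_{\rho/2}(y)$ by at most $C$ balls $B_{\rho/8}(y_i)$ with $y_i\in B_{\rho/2}(y)$, and apply~\eqref{EqAbs} in each $B_{\rho/4}(y_i)$. Since $B_{\rho/2}(y_i)\subset B_1$, this gives
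$$\Theta\le C\delta\,\Theta+CC_\delta\|h\|_{L^1(B_1)}.$$
For $\delta$ small we get $\Theta\le C\|h\|_{L^1(B_1)}$, which proves the theorem.\qed

\section{Radial solutions and optimality}\label{AppEx}

Let $\Omega$ be a ball or an annulus centered at the origin, and let $f$ satisfy Assumption~\ref{Ass}. For every $M>0$, problem~\eqref{EqG} has a radial solution with maximum $M$, for some $\lambda>0$. Indeed, as $f\ge f(0)>0$ on $[0,M]$, the map $u\mapsto M\,Gf(u)/\|Gf(u)\|_{L^\infty}$ is a continuous and compact map of the set of continuous radial functions with $0\le u\le M$ into itself. It has a fixed point by Schauder's theorem.

\begin{proposition}\label{PropAnn}
Let $\Omega=\{1<|x|<2\}$ and let $f$ satisfy Assumption~\ref{Ass}. If $Mf'(M)\le\Pi f(M)$ with $\Pi\ge1$, then the index of a radial solution with maximum $M$ is bounded by a constant depending only on $n$ and $\Pi$.
\end{proposition}
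\begin{proof}
The variable $s=|x|^{-N}$ runs over an interval of length at least $1/2$, and
$$-u_{ss}=N^{-2}|x|^{2n-2}\lambda f(u)\ge N^{-2}\lambda f(u).$$
In particular $u$ is concave in $s$. Let $\delta=1/(2\Pi)$. By concavity, $u\ge(1-\delta)M$ on an interval of length $\delta/2$. On this interval $f(u)\ge f(M)-\delta Mf'(M)\ge f(M)/2$. Comparing $u$ with a parabola there, we get
$$M\ge\frac{\lambda f(M)}{2N^2}\cdot\frac{(\delta/2)^2}8.$$
Hence $\lambda f'(u)\le\lambda f'(M)\le256N^2\Pi^3$. The index is thus at most the number of Dirichlet eigenvalues of $\Omega$ below this value.
\end{proof}

We now take $f(t)=e^t$ and $\Omega=B_1$.

\textbf{The linear growth is optimal.} Let $n\ge3$. A radial solution with maximum $M$ decreases with $r=|x|$, so
$$-u'(r)=\lambda r^{1-n}\int_0^rs^{n-1}e^{u(s)}\ds\ge\frac{\lambda r}ne^{u(r)}.$$
Integrating, we find $\lambda e^{u}\le2n/r^2$, and in particular $\lambda\le2n$. The Cwikel--Lieb--Rozenblum inequality~\cite[Theorem~XIII.12]{RS} bounds the number of negative eigenvalues of $-\Delta-Y$, for $Y\ge0$, by $C\int Y^{n/2}\dx$. Therefore
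$$\ind(u)\le C\int_{B_1}\min\big(|x|^{-2},e^M\big)^{n/2}\dx\le C(1+M).$$
Since $M$ is arbitrary, the order in Corollary~\ref{CorEx}(i) cannot be lowered.

\textbf{The range of dimensions is optimal.} For $n\ge10$ the minimal solutions have index zero and increase to $-2\log|x|$ as $\lambda\to2(n-2)$~\cite{JL}. For $n=2$ and $s>0$ the functions
$$u_s(x)=2\log\frac{1+s}{1+s|x|^2}$$
solve~\eqref{EqG} with $\lambda=8s/(1+s)^2$, and $u_s(0)\to+\infty$ as $s\to+\infty$. A stereographic projection transforms $Q_{u_s}$ into the form of $-\Delta_{S^2}-2$ on a spherical cap. On the whole sphere this operator has exactly one negative eigenvalue, so $\ind(u_s)\le1$.

\begin{thebibliography}{99}\small

\bibitem{BL} A.~Bahri and P.-L.~Lions, \emph{Solutions of superlinear elliptic equations and their Morse indices}, Comm. Pure Appl. Math., 45 (1992), pp.~1205--1215.

\bibitem{Star} \emph{Boundary regularity without convexity and finite Morse index bounds}, preprint, arXiv:2612.47311.

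\bibitem{Cabre} X.~Cabr\'e, \emph{Stable solutions to reaction-diffusion elliptic problems}, preprint, arXiv:2603.03161.

\bibitem{CFRS} X.~Cabr\'e, A.~Figalli, X.~Ros-Oton and J.~Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math., 224 (2020), pp.~187--252.

\bibitem{CC} A.~C\'ordoba and D.~C\'ordoba, \emph{A pointwise estimate for fractionary derivatives with applications to partial differential equations}, Proc. Natl. Acad. Sci. USA, 100 (2003), pp.~15316--15317.

\bibitem{CR} M.~G.~Crandall and P.~H.~Rabinowitz, \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Rational Mech. Anal., 58 (1975), pp.~207--218.

\bibitem{Dancer08} E.~N.~Dancer, \emph{Finite Morse index solutions of exponential problems and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 25 (2008), pp.~173--179.

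\bibitem{Dancer13} E.~N.~Dancer, \emph{Some bifurcation results for rapidly growing nonlinearities}, Discrete Contin. Dyn. Syst., 33 (2013), pp.~153--161.

\bibitem{DF} E.~N.~Dancer and A.~Farina, \emph{On the classification of solutions of $-\Delta u=e^u$ on $\R^N$: stability outside a compact set and applications}, Proc. Amer. Math. Soc., 137 (2009), pp.~1333--1338.

\bibitem{DRT} A.~Dekkers, A.~Rozanova-Pierrat and A.~Teplyaev, \emph{Mixed boundary valued problems for linear and nonlinear wave equations in domains with fractal boundaries}, Calc. Var. Partial Differential Equations, 61 (2022).

\bibitem{Erneta} I.~U.~Erneta, \emph{Boundary H\"older continuity of stable solutions to semilinear elliptic problems in $C^{1,1}$ domains}, J. Reine Angew. Math. (2024).

\bibitem{Farina} A.~Farina, \emph{On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl., 87 (2007), pp.~537--561.

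\bibitem{FZ} A.~Figalli and Y.~R.-Y.~Zhang, \emph{Uniform boundedness for finite Morse index solutions to supercritical semilinear elliptic equations}, Comm. Pure Appl. Math., 77 (2024); arXiv:2106.10959.

\bibitem{Gelfand} I.~M.~Gelfand, \emph{Some problems in the theory of quasilinear equations}, Amer. Math. Soc. Transl. (2), 29 (1963), pp.~295--381.

\bibitem{GNY} A.~Grigor'yan, Yu.~Netrusov and S.-T.~Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, in Surveys in Differential Geometry IX, International Press, 2004, pp.~147--217.

\bibitem{JL} D.~D.~Joseph and T.~S.~Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal., 49 (1973), pp.~241--269.

\bibitem{Kumagai} K.~Kumagai, \emph{Uniformly boundedness of finite Morse index solutions to semilinear elliptic equations with rapidly growing nonlinearities in two dimensions}, preprint, arXiv:2505.08702.

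\bibitem{Mosco} U.~Mosco, \emph{Convergence of convex sets and of solutions of variational inequalities}, Adv. Math., 3 (1969), pp.~510--585.

\bibitem{MHY} F.~Mtiri, A.~Harrabi and D.~Ye, \emph{Explicit estimates for solutions to higher order elliptic PDEs via Morse index}, arXiv:1511.04907.

\bibitem{Rab} P.~H.~Rabinowitz, \emph{Some global results for nonlinear eigenvalue problems}, J. Funct. Anal., 7 (1971), pp.~487--513.

\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.

\bibitem{Simon} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations, 5 (1997), pp.~391--407.

\bibitem{Weinberger} H.~F.~Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal., 43 (1971), pp.~319--320.

\bibitem{Yang} X.-F.~Yang, \emph{Nodal sets and Morse indices of solutions of super-linear elliptic PDEs}, J. Funct. Anal., 160 (1998), pp.~223--253.

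\end{thebibliography}
\end{document}
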